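# Unbounded solutions of the polyharmonic Dirichlet problem on convex domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the solution of $(-\Delta)^mu=f$, with zero Dirichlet data and $f\in C_0^\infty$, can be unbounded on a bounded convex domain of $\mathbb R^n$. This happens for $m=4$ and for all large $m$, in every sufficiently high dimension. In contrast, Kozlov–Maz'ya ($n=2$) and Mayboroda–Maz'ya ($m=2$) proved that on convex domains even $\nabla^mu$ is bounded. For every $p>2$ we obtain examples with $u\notin L^p$. We replace boundary conditions by orthogonality to a null space, and study the resulting projection explicitly on a model domain. Its complex poles produce singular solutions on convex cones. As a consequence, the Fontana–Morpurgo exponential inequality has no analogue for $\Delta^2$ on general convex domains.

## 1. Prologue

Let $\Omega\subset\mathbb R^n$ be a bounded domain, let $f\in C_0^\infty(\Omega)$, and consider the problem
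$$(-\Delta)^mu=f,\qquad u\in H_0^m(\Omega).\tag{1}$$
A convex domain lies in a half-space at each boundary point, so one expects $u$ to be no worse than it is on a half-space:
$$\nabla^mu\in L^\infty(\Omega)\quad\text{if $\Omega$ is convex.}\tag{2}$$

For $m=1$ this follows from a barrier argument. Kozlov and Maz'ya [KM] proved (2) for all $m$ in the plane, and Mayboroda and Maz'ya [MM1] proved it for $m=2$ in all dimensions. On arbitrary domains $u$ itself is bounded when $n\le 2m+2$ (see [Ma]), and sharp derivative bounds are known when $n\le 2m+1$ [MM2]. The unbounded solutions of Maz'ya and Nazarov [MN] involve a fourth order operator other than $\Delta^2$, on a nonconvex cone. We refer to [BM] and [KMR] for accounts of the subject. To our knowledge it has remained open whether (2) holds for all $m$ and $n$, and even whether convexity forces $u$ to be bounded.

The question can be phrased without boundary conditions. Fontana and Morpurgo [FM] obtained a sharp Moser–Trudinger inequality for $g-Rg$ on the ball, where $R$ is the harmonic Bergman projection. Their idea was to single out the canonical solution of the Poisson equation, the one orthogonal to the null space of $\Delta$, and to read its boundary behavior from an explicit formula for the projection. If $m=2j$ and $u$ solves (1), then $\Delta^ju$ is exactly the canonical solution of $\Delta^jv=f$.

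We consider a similar projection on an interval, at a complex frequency. The projection is then given by the inverse of an explicit Gram matrix, and it has poles. We prove that a pole in the left half-plane forces unbounded solutions on convex domains of high dimension, and that such a pole exists when $m=4$. Thus the answer to both questions above is negative.

## 2. Statements of main results

Functions are complex valued. We write $\|\cdot\|_m$, $\|\cdot\|_0$, $\|\cdot\|_{-m}$ for the norms of $H_0^m$, $L^2$ and $H^{-m}=(H_0^m)'$. The pairing $\langle f,g\rangle=\int fg$ is *bilinear*, and "symmetric" refers to it. The ball of center $0$ and radius $r$ is $B_r$.

**Theorem 1.** *Let $m=4$, or let $m$ be sufficiently large. For every sufficiently large $n$ there exist a bounded convex domain $\Omega\subset\mathbb R^n$, with boundary smooth except at one point, and a real $f\in C_0^\infty(\Omega)$, such that the solution of (1) is unbounded.*

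The exceptional point is therefore irregular in the sense of [Ma], although the complement of $\Omega$ contains a half-space there.

To state a quantitative version, let $I=(-1,1)$ and
$$A(\sigma)=\Big(-\frac{d^2}{dY^2}-\sigma\Big)^m:H_0^m(I)\to H^{-m}(I),\qquad\sigma\in\mathbb C.$$
This is a compact perturbation of $A(0)$, and it is invertible for $\sigma\le0$. Hence the set $\Sigma_m$ where it is not invertible is discrete. This set is also symmetric about the real axis. Put
$$\theta_m=\sup\{|\arg\sigma|:\sigma\in\Sigma_m\}.$$

**Theorem 2.** *Suppose that $\theta_m>\pi/2$ and*
$$\frac{2}{1-\sin\theta_m}<p<\infty.\tag{3}$$
*For every sufficiently large $n$ there exist $\Omega$ and $f$ as in Theorem 1 such that the solution of (1) is not in $L^p(\Omega)$.*

We will see that $\theta_m\to\pi$, so every finite $p>2$ satisfies (3) for large $m$.

Let $R_j$ be the orthogonal projection of $L^2(\Omega)$ onto the null space of $\Delta^j$.

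**Corollary 3.** *In Theorem 2 let $m=2j$, for instance $j=2$. There is $g\in C^\infty(\mathbb R^n)$ with $g-R_jg\notin L^p(\Omega)$. In particular*
$$\int_\Omega\exp\big(\alpha|g-R_jg|^\beta\big)\,dx=\infty\qquad\text{for all }\alpha,\beta>0.$$

The proofs pass through dimensions $1$, $2$ and $n$, in this order. In dimension one we use the Gram determinant
$$G_m(x)=\det\Big[\int_0^1t^{i+j}e^{-xt}\,dt\Big]_{i,j=0}^{m-1}.$$

**Theorem 4.** *a) If $G_m(x)=0$, then $-x^2/16\in\Sigma_m$.*

*b) Only finitely many points of $\Sigma_m$ have nonpositive real part.*

*c) For each $\tau\in\Sigma_m$ the kernel of $A(\tau)$ is spanned by a function $\phi$ with $\langle A'(\tau)\phi,\phi\rangle=1$, and near $\tau$*
$$A(\sigma)^{-1}=\frac{\langle\,\cdot\,,\phi\rangle\phi}{\sigma-\tau}+\text{holomorphic}.\tag{4}$$

*d) $\theta_4>\pi/2$, and $\theta_m\to\pi$ as $m\to\infty$.*

By b), if $\theta_m>\pi/2$ then the supremum defining $\theta_m$ is attained, and $\theta_m<\pi$. The next theorem is the main technical step.

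**Theorem 5.** *Let $\tau\in\Sigma_m$ with $\arg\tau=\theta_m>\pi/2$. Every neighborhood of $\tau$ contains a point $z_0$ with the following property. There is a smooth convex domain $\omega\subset\mathbb R^2$, equal outside a bounded set to a sector $S$ with vertex $0$ and opening less than $\pi$, such that*
$$P(z)=(-\Delta-z)^m:H_0^m(\omega)\to H^{-m}(\omega)$$
*is not injective at $z_0$, and is invertible for all $z\ne z_0$ near $z_0$.*

**Theorem 6.** *Let $z_0$ be as in Theorem 5, with $\theta=\arg z_0\in(\pi/2,\pi)$. For every large $n$ there exist an open convex cone $K\subset\mathbb R^n$, smooth away from its vertex, a number $\lambda_n\in\mathbb C$, and a nonzero $v\in H_0^m(K\cap S^{n-1})$, such that $\Delta^m\big(|x|^{\lambda_n}v(x/|x|)\big)=0$ in $K$ and*
$$\lim_{n\to\infty}\frac{\operatorname{Re}\lambda_n}{n}=-\frac{1-\sin\theta}{2}.\tag{5}$$

Several ingredients have a history. For $m=2$ the points of $\Sigma_m$ are the squares of the Papkovich–Fadle eigenvalues, and the determinants $G_m$ are studied in [CDHI]. Our argument for large $m$ is the one Yang and Lee [YL] used for zeros of partition functions. Theorem 5 combines a thin strip reduction, as in [FS], with a complex piecewise linear potential, as in [Re]. The use of the maximum principle to pass from approximate to true eigenvalues is familiar from [TZ]. Theorem 6 exploits the principle that elliptic equations in high dimension behave like parabolic ones; see [Da].

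We do not obtain an explicit dimension. We also leave undecided $m=3$ and finitely many values $m\ge5$. For any of these it would suffice to find a zero of $G_m$ with $|\arg x|<\pi/4$. We expect such a zero for every $m\ge5$, but not for $m=3$.

## 3. The projection on an interval: proof of Theorem 4

We first record the localization rules used throughout. Let $P$ have order $2m$, with coefficients bounded together with their derivatives. If $0\le\chi\le1$ and the derivatives of $\chi$ of positive order are $O(\kappa)$, with $\kappa\le1$, Leibniz's rule gives
$$\|P(\chi v)\|_{-m}\le C\|Pv\|_{-m}+C\kappa\|v\|_{H^m(\operatorname{supp}\nabla\chi)}.\tag{6}$$
For a partition of unity made of such functions, with bounded overlap,
$$\sum_j\|P(\chi_jv)\|_{-m}^2\le C\|Pv\|_{-m}^2+C\kappa^2\|v\|_m^2.\tag{7}$$
If two domains agree in a unit neighborhood of the support of a distribution, its $H^{-m}$ norms on the two domains are comparable. Finally, a bounded symmetric operator from a Hilbert space to its dual is invertible if it is bounded below, since its range is closed and has trivial annihilator.

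**Lemma 7.** *On a half-line or a half-plane,*
$$\|v\|_m\le C\|(-\Delta-z)^mv\|_{-m},\qquad v\in H_0^m,$$
*uniformly for $z$ in compact subsets of $\mathbb C\setminus[0,\infty)$.*

**Proof.** Let the domain be $\{y>0\}$, and let $\xi$ be the tangential frequency ($\xi=0$ on a half-line). Put $q=\sqrt{\xi^2-z}$, so that $\operatorname{Re}q\asymp|q|\asymp1+|\xi|$. The multiplier $J=(q+\partial_y)^m$ is an isomorphism from $H^m$ to $L^2$ on the whole space. Its inverse is convolution in $y$ with $y_+^{m-1}e^{-qy}/(m-1)!$, which preserves support in $\{y\ge0\}$. Thus $J:H_0^m\to L^2$ is an isomorphism on $\{y>0\}$, and $(-\Delta-z)^m=J^tJ$. ///

**Proof of a).** Let $q=x/4$. If $G_m(x)=0$, there is a nonzero polynomial $r$ of degree less than $m$ such that $re^{-qt}$ is orthogonal on $(0,2)$ to $t^je^{-qt}$ for all $j<m$. In other words, it is orthogonal to the null space of $(\partial+q)^m$, to which it belongs. The $m$-fold primitive $g$ of $re^{-2qt}$ starting at $0$ then lies in $H_0^m(0,2)$. The function $v=e^{qt}g$ satisfies $(\partial-q)^mv=re^{-qt}$, hence $(\partial^2-q^2)^mv=0$. So $-q^2\in\Sigma_m$. ///

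**Proof of b).** Let $\sigma\in\Sigma_m$, with $\operatorname{Re}\sigma\le0$ and $|\sigma|=\ell^2$ large. Rescale a null function to a function $v$ on $(-\ell,\ell)$, and split $v$ in two with cutoffs whose derivatives are $O(1/\ell)$. Lemma 7 and (6) give $\|v\|_m\le C\ell^{-1}\|v\|_m$. Hence $\ell$ is bounded. ///

**Proof of c).** Extend a null function $\phi\ne0$ by zero. Its Fourier transform satisfies
$$(\xi^2-\tau)^m\hat\phi(\xi)=r_1(\xi)e^{-i\xi}+r_2(\xi)e^{i\xi},\qquad\deg r_1,\deg r_2\le m-1,$$
where the coefficient of $\xi^{m-1}$ in $r_1$ is a nonzero multiple of $\phi^{(m)}(1)$. The right side vanishes to order $m$ at the two points $\pm\sqrt\tau$, so neither polynomial is zero. The Wronskian of its two terms is $r_1r_2'-r_1'r_2+2ir_1r_2$. This polynomial has degree $\deg r_1+\deg r_2$, and vanishes to order $m-1$ at both points. Therefore $\deg r_1=m-1$, that is $\phi^{(m)}(1)\ne0$. It follows that the kernel is one-dimensional, and that $\phi$ is even or odd.

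A commutation gives, in $I$,
$$(-\partial^2-\tau)^m(Y\phi')=-2\tau A'(\tau)\phi.$$
Multiply by $\phi$ and integrate by parts. Only one boundary term survives at each endpoint, and we get
$$2\tau\langle A'(\tau)\phi,\phi\rangle=\pm\big[Y\phi^{(m)}(Y)^2\big]_{-1}^1=\pm2\phi^{(m)}(1)^2\ne0.$$
Normalize $\phi$ as stated. The inverse $A(\sigma)^{-1}$ is meromorphic. A pole of order at least two would give $\phi_1$ with $A(\tau)\phi_1+A'(\tau)\phi=0$, and pairing with $\phi$ excludes this. The residue $B$ and the constant term $B_0$ satisfy $A(\tau)B=0$ and $A'(\tau)B+A(\tau)B_0=\mathrm{Id}$. Pairing with $\phi$ gives (4). ///

**Proof of d) for $m=4$.** Let $F(\xi^2)=\xi\tan\xi$. Suppose that at a nonreal point $\tau$ we have $F'(\tau)\ne0$ and the Schwarzian derivative $\mathcal SF(\tau)$ vanishes. Then $F$ agrees with a Möbius function up to $O((\sigma-\tau)^4)$. So, for suitable constants,
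$$\frac{(a_0+a_1\xi^2)\cos\xi+(b_0+b_1\xi^2)\,\xi\sin\xi}{(\xi^2-\tau)^4}$$
is entire and nonzero. It is $O(|\xi|^{-5})$ on $\mathbb R$. By the Paley–Wiener theorem it is the Fourier transform of a function in $H_0^4(I)$, and $A(\tau)$ annihilates this function. Thus $\tau\in\Sigma_4$.

Write $2\xi=is$. From $(\xi\tan\xi)'=(\xi+\sin\xi\cos\xi)/\cos^2\xi$ and the chain rule for the Schwarzian,
$$4\xi^2\,\mathcal SF(\xi^2)=2-\frac{8\sinh s}{s+\sinh s}+\frac{6(1+\cosh s)^2}{(s+\sinh s)^2}-\frac6{s^2}=\frac{-2E(s)}{s^2(s+\sinh s)^2},$$
where
$$E(s)=3\sinh^2s+(2s^3+6s)\sinh s-6s^2\cosh s-s^4-3s^2.$$
We have $e^{-s}E(s)=\frac34e^s+(s-1)^3(1+\rho(s))$, with
$$(s-1)^3\rho(s)=1-e^{-s}\big(s^4+3s^2+\tfrac32\big)-e^{-2s}(s^3+3s^2+3s)+\tfrac34e^{-3s}.$$

Let $s_0=6.4+5.5i$. On the disc $|s-s_0|\le0.3$ we have $|s|<8.75$, $|s-1|>7.4$ and $|e^{-s}|<0.00225$, so $|\rho|<15/400$. Moreover
$$i\pi+\log\tfrac43+3\log(s_0-1)=6.414\ldots+i\,5.525\ldots$$
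Hence the map
$$\Psi(s)=i\pi+\log\tfrac43+3\log(s-1)+\log(1+\rho(s))$$
satisfies $|\Psi(s)-s_0|<0.04+0.9/7.4+0.04<0.3$ on the disc. By Brouwer's theorem it has a fixed point $s$, and then $E(s)=0$. At this point $s+\sinh s\ne0$ and $\operatorname{Re}s>\operatorname{Im}s>0$. So $\tau=-s^2/4$ belongs to $\Sigma_4$ and has negative real part. ///

**Proof of d) for large $m$.** Let $L_j$ be the Laguerre polynomials, orthonormal for $e^{-t}dt$ on $(0,\infty)$, and put
$$F_m(x)=\det\Big[\int_0^xL_iL_je^{-t}dt\Big]_{i,j=0}^{m-1}=c_mx^{m^2}G_m(x),\qquad c_m>0.$$
For $j<m$ we have
$$|L_j(t)|\le\sum_k\frac{(m|t|)^k}{k!^2}\le e^{2\sqrt{m|t|}}\le e^{4m+|t|/4}.$$
Hence the functions $U_m(x)=m^{-2}\log|F_m(mx)|$ are locally uniformly bounded above. Also $U_m(x)\to0$ for real $x\ge20$, because the entries of the matrix then differ from those of the identity by at most $2e^{-2m}$.

Heine's formula
$$G_m(x)=\frac1{m!}\int_{[0,1]^m}\prod_{i<j}(t_i-t_j)^2e^{-x\sum t_i}\,dt$$
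gives $G_m(mx)\le e^{m^2}G_m(m)$ for $x>0$. Since $F_m(m)\le1$,
$$U_m(x)\le\log(ex),\qquad x>0.\tag{8}$$

Fix $\beta\in(0,\pi/2)$, and suppose that infinitely many $G_m$ have no zeros in $\{|\arg x|<\beta\}$. The corresponding $U_m$ are harmonic there. By Harnack's inequality a subsequence converges to a harmonic function. This limit vanishes on $[20,\infty)$, hence on $(0,\infty)$ by analyticity, which contradicts (8). By a), $\theta_m>\pi-2\beta$ for all large $m$. ///

## 4. An eigenvalue on a planar convex set: proof of Theorem 5

The domain will be a slowly widening strip whose sides change slope at half-width $1$. The resonant half-widths form the set
$$\mathcal D=\{d>0:d^2\tau\in\Sigma_m\},$$
which is finite and contains $1$. The proof has five steps.

- Step 1: we give a criterion for eigenvalues and study a model operator.
- Step 2: we define the domain and straighten it.
- Step 3: we estimate $P(z)$ away from the resonant widths.
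- Step 4: we estimate $P(z)$ near the resonant widths.
- Step 5: we combine the estimates and exhibit an approximate eigenfunction.

**Convention.** *In this section constants may depend on $m$ and $\tau$, but not on the small parameter $h$ introduced in Step 2.*

### Step 1: A criterion and a model operator

**Lemma 9.** *Let $T(z)$ be a holomorphic family of Fredholm operators of index zero near a closed disc. Suppose that $\|v\|\le M\|T(z)v\|$ for all $v$ and all $z$ on the boundary circle, and that this inequality fails for some $v$ and some interior $z$. Then $T(z)$ has a nontrivial kernel at some interior point, and there are only finitely many such points.*

**Proof.** If there were no such point, $T(z)^{-1}$ would be holomorphic, and the maximum principle would bound its norm by $M$ throughout the disc. Finiteness follows from the analytic Fredholm theorem. ///

For $b>1$ let $W_1(t)=\min(t,bt)$. Let $W_d(t)=t$ if $d>1$, and $W_d(t)=bt$ if $d<1$. Define on $\mathbb R$
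$$M_d(\zeta)=-\partial_t^2-d^2\big(\zeta+2\tau W_d(t)\big).$$

**Lemma 10.** *There exist $b>1$, $R>0$ and $\zeta_0$ with $|\zeta_0|<R$, such that*
$$\|a\|_0\le C\|M_d(\zeta)a\|_0\tag{9}$$
*for all Schwartz functions $a$, all $|\zeta|=R$ and all $d\in\mathcal D$, while*
$$\inf\{\|M_1(\zeta_0)a\|_0:\ a\in C_0^\infty(\mathbb R),\ \|a\|_0=1\}=0.\tag{10}$$

**Proof.** Let $\gamma=2d^2\tau$. An integration by parts shows that $|\operatorname{Im}\int a''W_d\bar a|\le b\|a'\|_0\|a\|_0$. Hence
$$\|a''+\gamma W_da\|_0^2\ge\|a''\|_0^2+|\gamma|^2\|W_da\|_0^2-2|\operatorname{Re}\gamma|\,\|a''\|_0\|W_da\|_0-C\|a'\|_0\|a\|_0.$$
Since $\gamma$ is not real, for bounded $\zeta$ we obtain
$$\|a''\|_0+\|W_da\|_0\le C\big(\|M_d(\zeta)a\|_0+\|a\|_0\big).$$
By compactness, (9) holds provided that no $M_d(\zeta)$ with $|\zeta|=R$ has a null function in $L^2$.

If $d\ne1$ there are no such null functions for any $\zeta$. Indeed the Fourier transform of one would be a multiple of the exponential of an odd polynomial.

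For $d=1$ choose $\alpha,\beta$ with $\alpha^3=-2\tau$, $\beta^3=2b\tau$ and $|\arg\alpha|,|\arg\beta|<\pi/3$. The solutions which are square integrable on $t>0$ and on $t<0$ are the multiples of the Airy functions $\mathrm{Ai}(\alpha t-\zeta/\alpha^2)$ and $\mathrm{Ai}(-\beta t-\zeta/\beta^2)$, respectively. They match at $0$ exactly when
$$\mathrm{Ai}(-\zeta/\alpha^2)\,\mathrm{Ai}'(-\zeta/\beta^2)+\frac\alpha\beta\,\mathrm{Ai}'(-\zeta/\alpha^2)\,\mathrm{Ai}(-\zeta/\beta^2)=0.$$
As $b\to\infty$ the left side converges locally uniformly to $\mathrm{Ai}'(0)\mathrm{Ai}(-\zeta/\alpha^2)$. By Hurwitz's theorem, for large $b$ it has a zero $\zeta_0$ and does not vanish identically. Choose $R>|\zeta_0|$ so that no zero has modulus $R$. Truncating and mollifying the null function gives (10). ///

### Step 2: The domain

Fix a smooth concave function $\widetilde W$ equal to $W_1$ outside $[-1,1]$. For small $h>0$ put
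$$\epsilon=h^3,\qquad\eta=h^{9/8},\qquad w(x)=1+\epsilon\widetilde W(x),\qquad z=\tau+h^2\zeta,\quad|\zeta|\le R.$$
Let $\omega=\{(x,y):|y|<w(x)\}$ and $P=P(z)$. This set is convex, and for $x\ge1$ it coincides with a sector with vertex $(-1/\epsilon,0)$.

There are constants $0<d_0<\frac14\min\mathcal D$ and $d_1>4\max\mathcal D$ such that
$$\|v\|_m\le C\|Pv\|_{-m}\quad\text{if $v$ is supported in $\{w\le2d_0\}$ or in $\{w\ge d_1\}$.}\tag{11}$$
In the first case, Poincaré's inequality in $y$ makes $P$ coercive when $d_0$ is small. In the second, split $v$ with a cutoff in $y$ which passes from $0$ to $1$ on $[-d_1/2,d_1/2]$. Near the support of each piece $\omega$ is a half-plane, so Lemma 7 applies. The error in (6) is $O(1/d_1)$, and is absorbed when $d_1$ is large.

We now round off the tip of $\omega$ inside $\{w<d_0/4\}$, obtaining a smooth convex subset, which we still call $\omega$. This does not affect (11).

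In the range $d_0/2\le w\le4d_1$ we use the coordinates
$$X=\int_0^x\frac{dx'}{w(x')},\qquad Y=\frac y{w(x)}\in I.$$
They preserve the norms $\|\cdot\|_{\pm m}$ up to constants. We have $w\partial_x=\partial_X-w'Y\partial_Y$ and $w\partial_y=\partial_Y$, and all derivatives of $w$ of positive order are $O(\epsilon)$. So, for $v$ supported in $\{d_0\le w\le2d_1\}$,
$$\|w^{2m}Pv-Q(zw^2)v\|_{-m}\le C\epsilon\|v\|_m,\qquad Q(\sigma)=\sum_{j=0}^m\binom mj(-\sigma)^j(-\Delta_{X,Y})^{m-j}.\tag{12}$$
For constant $\sigma$ we have $Q(\sigma)=A(\sigma-D^2)$, where $D=-i\partial_X$.

### Step 3: Estimates away from the resonant widths

We claim that on the strip $\mathbb R\times I$, for $d_0\le d\le2d_1$,
$$\operatorname{dist}(d,\mathcal D)\,\|v\|_m\le C\|Q(d^2\tau)v\|_{-m}.\tag{13}$$
Take the Fourier transform in $X$. For a suitably large $\xi_0$ the operator is coercive on functions with frequencies $|\xi|\ge\xi_0$. For $|\xi|\le\xi_0$ the point $d^2\tau-\xi^2$ stays in a compact subset of $\{\theta_m\le\arg\sigma<\pi\}$. By the maximality of $\theta_m$, the only poles of $A^{-1}$ in this sector are the points $d'^2\tau$ with $d'\in\mathcal D$. They are simple, and
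$$|d^2\tau-\xi^2-d'^2\tau|\ge|d^2-d'^2|\operatorname{Im}\tau.$$
This proves (13).

Let $\omega'=\omega\cap\{\operatorname{dist}(w,\mathcal D)\ge\eta\}$. Take a partition of unity $\chi_j(x)=\chi(h^{3/2}x-j)$ with $\chi\in C_0^\infty$. On the support of each $\chi_j$ the function $w$ varies by $O(h^{3/2})=o(\eta)$. If this support meets $\omega'$, then
$$\eta\|\chi_jv\|_m\le C\|P(\chi_jv)\|_{-m}.$$
This follows either from (11), or from (12) and (13) after freezing $zw^2$. Summing by means of (7), we get for all $v\in H_0^m(\omega)$
$$\|v\|_{H^m(\omega')}\le C\eta^{-1}\big(\|Pv\|_{-m}+h^{3/2}\|v\|_m\big).\tag{14}$$

Combining (14) with Gårding's inequality $\|v\|_m\le C(\|Pv\|_{-m}+\|v\|_0)$ gives
$$\|v\|_m\le C\eta^{-1}\|Pv\|_{-m}+C\|v\|_{L^2(\omega\setminus\omega')}.$$
Since $\omega\setminus\omega'$ is bounded, $P$ has closed range and finite-dimensional kernel. Being symmetric, it is Fredholm of index zero.

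### Step 4: Estimates near the resonant widths

**Proposition 11.** *Let $|\zeta|=R$ and $d\in\mathcal D$. If $v\in H_0^m(\omega)$ is supported in $\{|w-d|\le2\eta\}$, then $\|v\|_m\le Ch^{-2}\|Pv\|_{-m}$.*

**Proof.** If $d\ne1$, move the origin of $X$ to the point where $w=d$. Let $\tau_d=d^2\tau$, let $\phi$ be the corresponding function of Theorem 4c), and put $\phi^*=A'(\tau_d)\phi$, so that $\langle\phi,\phi^*\rangle=1$. Write
$$P_0=A(\tau_d-D^2),\qquad P_1=A'(\tau_d-D^2),\qquad N=\|Pv\|_{-m}+\eta^2\|v\|_m.$$
Multiplying $zw^2-\tau_d$ by a cutoff in $(w-d)/\eta$, we obtain a smooth function $V(X)$ on $\mathbb R$ which equals $zw^2-\tau_d$ near the support of $v$. It satisfies $|V|\le C\eta$, and its derivatives of positive order are $O(\epsilon)$. Since $\epsilon\le\eta^2$, (12) gives
$$\|P_0v+VP_1v\|_{-m}\le CN.\tag{15}$$

Let $\chi\in C_0^\infty(\mathbb R)$ equal $1$ on $[-\xi_0,\xi_0]$, and define the Schwartz function
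$$a=\chi(D)\int_Iv(\cdot,Y)\phi^*(Y)\,dY.$$
By (4), the symbols
$$\big(\mathrm{Id}-\langle\cdot,\phi^*\rangle\phi\big)A(\tau_d-\xi^2)^{-1}\qquad\text{and}\qquad\xi^2A(\tau_d-\xi^2)^{-1}$$
are smooth for all real $\xi$. Using them at low frequencies, and coercivity at high frequencies, we get
$$\|v-a\phi\|_m+\|D^2\chi(D)v\|_m\le C\|P_0v\|_{-m}\le C\big(N+\eta\|v\|_m\big).\tag{16}$$

Next we apply to (15) the multiplier with symbol $\mathcal T(\xi)=-\xi^2\chi(\xi)A(\tau_d-\xi^2)^{-1}$. It is bounded from $H^{-m}$ to $L^2$ of the strip. Its commutator with $V$ has norm $O(\epsilon)$ between these spaces. Indeed the kernel of the commutator is $\check{\mathcal T}(X-X')(V(X')-V(X))$, which is $O(\epsilon(1+|X-X'|)^{-2})$ together with its derivatives. Moreover, by (4),
$$\mathcal T(\xi)A'(\tau_d-\xi^2)=\chi(\xi)\big(\langle\cdot,\phi^*\rangle\phi+O(\xi^2)\big).$$
Therefore, by (16),
$$\|-D^2\chi(D)v+Va\phi\|_0\le CN+C\eta\|D^2\chi(D)v\|_m\le CN.$$
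Pairing with $\phi^*$ in the variable $Y$ gives $\|(D^2-V)a\|_0\le CN$.

Let $V_d(X)=d^2(h^2\zeta+2\tau\epsilon W_d(X))$. Since $dw/dX=ww'$, the difference $V-V_d$ is $O(\eta^2)$ on the support of $v$. It also has Lipschitz constant $O(\epsilon)$ on $\mathbb R$. Commuting it with $\chi(D)$, we get $\|(V-V_d)a\|_0\le C\eta^2\|v\|_m$.

In the variable $t=hX$ we have $D^2-V_d=h^2M_d(\zeta)$, so (9) yields $\|a\|_0\le Ch^{-2}N$. As $a$ has bounded frequencies, (16) now gives
$$\|v\|_m\le Ch^{-2}\|Pv\|_{-m}+C(h^{-2}\eta^2+\eta)\|v\|_m.$$
The last term is absorbed, because $h^{-2}\eta^2=h^{1/4}$. ///

### Step 5: Existence of the eigenvalue

For each $d\in\mathcal D$ take a cutoff equal to $1$ on $\{|w-d|\le\eta\}$ and supported in $\{|w-d|\le2\eta\}$. Its derivatives are $O(\epsilon/\eta)$, and in $\omega$ they vanish outside $\omega'$. For $|\zeta|=R$, Proposition 11, (6) and (14) give
$$\|v\|_m\le Ch^{-2}\|Pv\|_{-m}+C\frac h\eta\|v\|_{H^m(\omega')}\le Ch^{-2}\|Pv\|_{-m}+Ch^{1/4}\|v\|_m.$$
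Hence, for small $h$,
$$\|v\|_m\le C_*h^{-2}\|Pv\|_{-m},\qquad v\in H_0^m(\omega),\quad|\zeta|=R.\tag{17}$$

Now let $\zeta=\zeta_0$ and $d=1$. Given $\kappa>0$, use (10) to choose a nonzero $a\in C_0^\infty$ with $\|M_1(\zeta_0)a\|_0\le\kappa\|a\|_0$. Put $v=a(hX)\phi(Y)$. On its support
$$zw^2-\tau=h^2\big(\zeta_0+2\tau W_1(hX)\big)+O(h^3).$$
Since $A(\tau)\phi=0$, formula (12) gives, in $H^{-m}$,
$$w^{2m}Pv=-h^2\big(M_1(\zeta_0)a\big)(hX)\,\phi^*(Y)+O(h^3\|v\|_m).$$
The implied constants here depend on $a$. Thus $\|Pv\|_{-m}\le(C\kappa+C_ah)h^2\|v\|_m$. If we take first $\kappa$ and then $h$ small, the inequality in (17) fails at $\zeta_0$.

Lemma 9 provides the required $z_0$, with $|z_0-\tau|<Rh^2$. A translation moves the vertex of the sector to $0$. ///

## 5. Cones in high dimension: proof of Theorem 6

The convex set $\omega$ agrees with $S$ at infinity, so $\omega\subset S$ and $\omega+S\subset\omega$. In particular $t\omega\subset\omega$ for $t\ge1$. Put
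$$k=\frac{n-3}2,\qquad c=\Big(\frac{|z_0|}{2|\cos\theta|}\Big)^{1/2},\qquad\delta=\frac ck,$$
and define
$$K=\{(x',x'')\in\mathbb R^2\times\mathbb R^{n-2}:\ x'\in t\omega\ \text{ for some }t>\delta|x''|\}.$$
This is an open cone, and it is convex because $t_1\omega+t_2\omega=(t_1+t_2)\omega$. Where $x''\ne0$ it is described by the condition
$$y:=\frac{x'}{\delta|x''|}\in\omega.$$
Near a point with $x''=0$ and $x'\ne0$ it coincides with $S\times\mathbb R^{n-2}$. So $\partial K\setminus\{0\}$ is smooth.

Let $L=-\delta^2\Delta_{S^{n-1}}$. Let $\mathcal X$ be the subspace of $H_0^m(K\cap S^{n-1})$ invariant under rotations of $x''$, with norm $\|v\|_{\mathcal X}^2=\langle(1+L)^mv,\bar v\rangle$. In polar coordinates
$$(-\Delta)^m(r^{k\Lambda}v)=\delta^{-2m}r^{k\Lambda-2m}\mathcal P(\Lambda)v,\qquad\mathcal P(\Lambda)=\prod_{j=0}^{m-1}\big(L-z_j(\Lambda)\big),$$
where, for bounded $\Lambda$,
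$$z_j(\Lambda)=\delta^2(k\Lambda-2j)(k\Lambda-2j+n-2)=Z(\Lambda)+O(\delta),\qquad Z(\Lambda)=c^2\Lambda(\Lambda+2).$$
The operators $\mathcal P(\Lambda):\mathcal X\to\mathcal X'$ are Fredholm of index zero. By averaging test functions over rotations, their null functions solve $\mathcal P(\Lambda)v=0$ in the sense of distributions.

Our choice of $c$ makes $Z(\Lambda_0)=z_0$ for
$$\Lambda_0=-1-ie^{i\theta},\qquad\operatorname{Re}\Lambda_0=-(1-\sin\theta).$$
It is therefore enough to show that every small disc centered at $\Lambda_0$ contains, for all large $n$, a point where $\mathcal P$ has a nontrivial kernel. Fix such a disc, so small that $Z(\Lambda)$ is nonreal on it and $P(Z(\Lambda))$ is invertible on its boundary. We will prove that, for $\Lambda$ on the boundary and $n$ large,
$$\|v\|_{\mathcal X}\le C\|\mathcal P(\Lambda)v\|_{\mathcal X'},\tag{18}$$
with $C$ independent of $n$.

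**Reduction to two variables.** Let $s=|x''|$. Invariant functions are functions on the hemisphere $\{(x',s)\in S^2:s>0\}$, with measure a constant multiple of $s^{2k}dA$. Set $\tilde v=\text{const}\cdot s^kv$, viewed as a function of $y$, with the constant chosen so that
$$\int_{S^{n-1}}|v|^2=\int_\omega|\tilde v|^2(1+|\delta y|^2)^{-3/2}dy.$$
Since $s^{-k}\Delta_{S^2}s^k=k(k-1)|\delta y|^2-2k$, the operator $L$ becomes
$$\tilde L=-\delta^2\Delta_{S^2}+\delta^2\big(k(k-1)|\delta y|^2-2k\big)=-g^{ij}(\delta y)\partial_i\partial_j+c^2|\delta y|^2+\delta L_1.\tag{19}$$
Here $g^{ij}(\xi)=(1+|\xi|^2)(\delta_{ij}+\xi_i\xi_j)$. The operator $L_1$ has order one. On each set $\{|\delta y|\le T\}$ its coefficients and their derivatives are bounded uniformly in $n$. The corresponding identity for quadratic forms has no boundary term at $s=0$, because $k>1$.

For each fixed $T$ we have
$$\|\tilde v\|_{H^m(|\delta y|<T)}\le C_T\|v\|_{\mathcal X}.\tag{20}$$
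To see this, extend $v$ by zero and let $v_1=(1+L)^{\lfloor m/2\rfloor}v$. On $\{|\delta y|<T+1\}$ the norm $\|v\|_{\mathcal X}$ controls the $L^2$ norms of $\tilde v$ and $\tilde v_1$. For odd $m$ it also controls that of $\nabla\tilde v_1$, by (19). Summing interior elliptic estimates over unit discs gives (20).

It follows that multiplication by a fixed compactly supported smooth function of $\delta y$ is uniformly bounded on $\mathcal X$, and that its commutator with $\mathcal P$ has norm $O(\delta)$. Also, for supports in $\{|\delta y|\le T\}$, the norms of $\mathcal X$ and $\mathcal X'$ are uniformly comparable to those of $H_0^m(\omega)$ and $H^{-m}(\omega)$. So it suffices to prove (18) separately for supports in $\{|\delta y|\ge T\}$ (including $s=0$) and in $\{|\delta y|\le2T\}$.

**Supports in $\{|\delta y|\ge T\}$.** Let $\mu_j=\langle L^jv,\bar v\rangle$ for $0\le j\le m$. By (19), $\mu_1\ge\frac12c^2T^2\mu_0$ for large $n$. The sequence $\mu_j$ is log-convex, by the spectral theorem on the sphere. Hence $\mu_{j+1}\ge\frac12c^2T^2\mu_j$ for all $j<m$. If $T$ is fixed large enough,
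$$\operatorname{Re}\langle\mathcal Pv,\bar v\rangle\ge\tfrac12\mu_m\ge\tfrac14\|v\|_{\mathcal X}^2,$$
which gives (18).

**Supports in $\{|\delta y|\le2T\}$.** Given a large $\ell$, choose a partition of unity on $\mathbb R^2$ with bounded overlap and derivatives $O(1/\ell)$, as follows. One function $\chi_0$ is supported in a disc $\{|y|\le\rho\}$, where $\rho$ depends on $\ell$. Each other $\chi_j$ is supported in a disc of radius $\ell$, on whose double $\omega$ agrees with a half-plane. This is possible because $\omega$ is a sector at infinity.

On the support of $\chi_0$ the conjugated operator $\widetilde{\mathcal P}$ differs from $P(Z(\Lambda))$ by $o(1)$ as $n\to\infty$. On each other disc meeting $\{|\delta y|\le2T\}$, with center $y_*$, it differs by $O(\delta\ell)$ from
$$\Big(-g^{ij}(\delta y_*)\partial_i\partial_j-\big(Z(\Lambda)-c^2|\delta y_*|^2\big)\Big)^m.$$
After a linear change of variables, Lemma 7 applies uniformly to these operators. Thus, for large $n$,
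$$\|\chi_j\tilde v\|_m\le C\|\widetilde{\mathcal P}(\chi_j\tilde v)\|_{-m}$$
for all $j$, with $C$ independent of $\ell$. By (7),
$$\|\tilde v\|_m\le C\|\widetilde{\mathcal P}\tilde v\|_{-m}+C\ell^{-1}\|\tilde v\|_m.$$
Fixing $\ell$ large completes the proof of (18).

Finally, given $\kappa>0$, approximate a null function of $P(z_0)$ by a nonzero $\tilde v\in C_0^\infty(\omega)$ with $\|P(z_0)\tilde v\|_{-m}\le\kappa\|\tilde v\|_m$. By (19),
$$\|\mathcal P(\Lambda_0)v\|_{\mathcal X'}\le(C\kappa+o(1))\|v\|_{\mathcal X}\qquad\text{as }n\to\infty.$$
For small $\kappa$ and large $n$ the inequality (18) therefore fails at $\Lambda_0$, and Lemma 9 applies. We obtain points $\Lambda_n\to\Lambda_0$ at which $\mathcal P$ has a nontrivial kernel. The numbers $\lambda_n=k\Lambda_n$ satisfy (5). ///

## 6. Conclusion: proofs of Theorems 1, 2 and Corollary 3

**Proof of Theorem 2.** Choose $z_0$ in Theorem 5 so close to $\tau$ that $\theta=\arg z_0$ lies in $(\pi/2,\pi)$ and $p>2/(1-\sin\theta)$. By Theorem 6, for every large $n$ we have a cone $K$ and a solution $U=|x|^\lambda v(x/|x|)$ with
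$$m-\frac n2<\operatorname{Re}\lambda<-\frac np.\tag{21}$$
Let $\Omega$ be the convex domain obtained from $K\cap B_4$ by rounding off the edge $\partial K\cap\partial B_4$, so that $\Omega\cap B_3=K\cap B_3$. Take $\chi\in C_0^\infty(B_3)$ equal to $1$ on $B_2$. The first inequality in (21) gives $\chi U\in H_0^m(\Omega)$. It remains to make the right-hand side compactly supported without losing the singularity.

Let $\mathcal N$ be the space of functions in $H^m(B_1)$ which vanish outside $K$ and satisfy $\Delta^mu=0$ in $K\cap B_1$. Caccioppoli's inequality, obtained by testing the equation with $\psi^{2m}\bar u$ for a cutoff $\psi$, reads
$$\|u\|_{H^m(B_{1/2})}\le C\|u\|_{L^2(B_1)},\qquad u\in\mathcal N.\tag{22}$$
Hence the dilation $(Eu)(x)=u(x/2)$ is a compact operator on $\mathcal N$. We have $EU=2^{-\lambda}U$. Let $\Pi$ be the Riesz projection of $E$ for this eigenvalue.

If $u\in\mathcal N\cap L^p(B_1)$, then by (22)
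$$\|E^{j+1}u\|_{H^m(B_1)}\le C\,2^{jn/p}\|u\|_{L^p(B_1)}.$$
On the range of $\Pi$ the operator $E$ has the single eigenvalue $2^{-\lambda}$, and $|2^{-\lambda}|>2^{n/p}$ by (21). Therefore
$$u\in\mathcal N\cap L^p(B_1)\quad\Longrightarrow\quad\Pi u=0.\tag{23}$$

The distribution $(-\Delta)^m(\chi U)\in H^{-m}(\Omega)$ vanishes in $\Omega\cap B_2$. So it is a limit in $H^{-m}(\Omega)$ of functions $f_i\in C_0^\infty(\Omega\setminus\overline{B_1})$. The corresponding solutions $u_i$ of (1) converge to $\chi U$ in $H_0^m(\Omega)$. Their restrictions to $B_1$ lie in $\mathcal N$, and $\Pi u_i\to U\ne0$. By (23), $u_i\notin L^p(\Omega)$ for large $i$. The same holds for its real part or its imaginary part, and we take for $f$ the corresponding part of $f_i$. ///

**Proof of Theorem 1.** Combine Theorem 2 with Theorem 4d). ///

**Proof of Corollary 3.** Let $u$ and $f$ be as in Theorem 2. Let $\Phi$ be the fundamental solution of $\Delta^j$, and put $g=\Phi*f\in C^\infty(\mathbb R^n)$. Then $\Delta^j(g-\Delta^ju)=0$ in $\Omega$. Since $u\in H_0^{2j}(\Omega)$, the function $\Delta^ju$ is orthogonal to the null space of $\Delta^j$. Hence $g-R_jg=\Delta^ju$.

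Extending $u$ by zero, we have $u=\Phi*\Delta^ju$. As $\Phi$ is locally integrable, $\Delta^ju\in L^p(\Omega)$ would imply $u\in L^p(\Omega)$, which is false. ///
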